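\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\para}{\par\medskip\refstepcounter{theorem}\noindent{\bf(\thetheorem)}\ }
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\ord}{ord}

\title{Direct summands of regular rings are conical}
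\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $x$ be a closed point of a complex variety whose local ring is a direct
summand, or more generally a pure subring, of a regular ring. We prove that
the completed local ring at $x$ is the completion of a positively graded
algebra defined over a number field. In particular, there are only countably
many such singularities. For rings of invariants of reductive groups, these
facts follow from Luna's slice theorem. We assume neither a group action nor
finiteness of the extension. We also prove that an isolated hypersurface
singularity which is a pure subring of a regular ring is of type $A$, $D$,
or $E$, in every dimension.
\end{abstract}

\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

\para
A homomorphism of commutative rings $R\to S$ is {\em pure} if
$M\to M\otimes_RS$ is injective for every $R$-module $M$. This is the case if
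$R$ is a direct summand of the $R$-module $S$. The basic example is the
inclusion $S^G\subset S$, where $G$ is a complex reductive group.

Many theorems on the singularities of $S^G$, for $S$ regular, have been
extended to arbitrary pure subrings of regular rings. In the setting of
complex varieties, such a subring is normal and has rational singularities
\cite{HR74}, \cite{Boutot}, and it is of klt type \cite{Schoutens},
\cite{BGLM}, \cite{Zhuang}. A direct summand of a polynomial ring is simple
as a module over its ring of differential operators \cite{Smith}.

\para
Luna's slice theorem \cite{Luna} gives information of a different kind. We
call a complete local $\C$-algebra {\em conical} if it is the completion at
the irrelevant ideal of a finitely generated graded algebra
$A=\bigoplus_{j\geq0}A_j$ with $A_0=\C$. A reductive quotient of a smooth
affine variety is \'etale locally the quotient of a representation. So its
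completed local rings are conical, and they fall into countably many
isomorphism classes.

Neither property holds for klt singularities in general. The terminal
threefold singularity $uv=x^5+y^5+x^3y^3$ is not conical, and the
singularities $uv=xy(x-y)(x-ty)$ have a modulus.

Mallory \cite[section~2.4]{Mallory} asks whether, in characteristic zero,
there is a direct summand of a regular ring which is not a ring of invariants.
Whatever the answer is, one can ask whether the two consequences of the slice
theorem hold for all direct summands. We prove that they do.

\begin{theorem}\label{main.thm}
Let $X$ be a complex variety, and $x\in X$ a closed point. Assume that
$\cO_{X,x}$ is a pure subring of a regular ring.
\begin{enumerate}
\item[\bf 1] $\hat\cO_{X,x}$ is conical. That is, it is the completion of a
finitely generated graded algebra $A=\bigoplus_{j\geq 0}A_j$ with $A_0=\C$.
\item[\bf 2] Any such graded algebra $A$ is defined over a number field.
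\end{enumerate}
In particular, only countably many rings $\hat\cO_{X,x}$ occur, up to
isomorphism.
\end{theorem}

\para
For module-finite extensions more is known. Gurjar conjectured that a normal
finite image of a smooth variety has quotient singularities, and this has
recently been proved \cite{ZXu}, \cite{Finite}. For extensions which are not
finite, we know of no earlier result in the direction of
Theorem~\ref{main.thm} beyond the slice theorem.

\para
Our second result is on hypersurfaces. An isolated hypersurface singularity
which is a quotient by a finite group has dimension two \cite{KW}, and so it
is a rational double point. Among cones over smooth projective hypersurfaces
of degree at least two, only quadrics can be direct summands of regular rings,
see \cite{Mallory} and \cite{HLS}. The following contains both statements.

\begin{theorem}\label{ADE.thm}
Let $X$ and $x$ be as in {\rm Theorem~\ref{main.thm}}. If $x$ is an isolated
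hypersurface singularity, then it is simple, that is, of type $A_k$, $D_k$,
$E_6$, $E_7$, or $E_8$.
\end{theorem}

The converse holds in dimension two. It also holds for type $A_1$ in an even
number of variables and in five variables \cite[section~4]{Mallory}. We do not
prove the converse in general.

\para
We explain the proofs. Composing a differential operator on $S$ with a
retraction $S\to R$ gives a differential operator on $R$, as Smith observed
\cite[Proposition~3.1]{Smith}. We apply the same operation to polynomial
functions of differential forms. The outcome is a valuative lifting property:
if all such functions are bounded at a form, then the form is a combination of
differentials of bounded elements, with bounded coefficients
(Proposition~\ref{lift.prop}).

For $1$-forms, this controls the poles of the symplectic form of $T^*U$, where
$U$ is the smooth locus of $X$. Using \cite{JM} and \cite{BCHM}, we deduce
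that, near $x$, the variety $T^*U$ is the complement of a closed subset of
codimension two or more in an affine symplectic variety $W$. Kaledin
\cite{Kaledin} conjectured that symplectic singularities are conical. After
the work of Namikawa and Odaka \cite{NO}, this was proved in the recent
preprint \cite{XZG}. Conjugating the grading of $W$ so that it commutes with
the scaling of the fibers, we get a grading of $X$.

Affine closures of cotangent bundles have been studied by Fu and Liu
\cite{FL}, who treat $2$-large reductive quotients, and by Kononenko
\cite{Kononenko}, who treats group compactifications. The passage from a
valuative inequality to finite generation follows a known pattern for big
anticanonical divisors, cf.~\cite{CXu}.

For $2$-forms, the lifting property gives Theorem~\ref{ADE.thm}. This proof
does not use \cite{JM}, \cite{BCHM}, or \cite{XZG}.

\para
The paper is arranged as follows.

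Chapter~0 (sections~\ref{pure.sec}--\ref{val.sec}) is preliminary.
Section~\ref{pure.sec} collects facts on purity and gradings, and
section~\ref{val.sec} facts on valuations.

Chapter~1 (sections~\ref{lift.sec}--\ref{field.sec}) contains the proof of
Theorem~\ref{main.thm}. We prove the lifting property in
section~\ref{lift.sec}, and construct $W$ in section~\ref{cotangent.sec}. The
two assertions of the theorem are proved in sections~\ref{grading.sec} and
\ref{field.sec}.

In Chapter~2 (sections~\ref{hyper.sec}--\ref{ex.sec}), we prove
Theorem~\ref{ADE.thm}, give an application to section rings, and show that
Theorem~\ref{ADE.thm} fails in positive characteristic.

\section*{\large Chapter~0. Preliminaries}

\section{Pure homomorphisms and conical rings}\label{pure.sec}

\para\label{setting.par}
A variety is an integral separated scheme of finite type over $\C$. Regular
rings are Noetherian. Differentials are taken over $\C$.

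Throughout, $X=\Spec R$ is an affine variety of dimension $d\geq 1$, and $x$
is a closed point with maximal ideal $\fm$. We assume that $R_\fm$ is a pure
subring of a regular ring. The $\fm$-adic completion of $R$ is denoted by
$\hat R$.

\begin{lemma}\label{reduction.lem}
There exist a smooth $\C$-algebra $S$ of finite type, a $\C$-algebra map
$R\to S$, and a maximal ideal $\fn$ of $S$ lying over $\fm$ such that the
following hold.
\begin{enumerate}
\item[\bf 1] $R_\fm\to S_\fn$ is pure. In particular, $R_\fm$ is normal.
\item[\bf 2] For each finitely generated $R_\fm$-submodule $M$ of
$R_\fm\otimes_RS$ containing $1$, there is an $R_\fm$-linear map $M\to R_\fm$
sending $1$ to $1$.
\item[\bf 3] There is an $\hat R$-linear map $\rho:\hat S\to\hat R$ with
$\rho(1)=1$, where $\hat S$ is the $\fn$-adic completion.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E$ be the injective hull of $R/\fm$, and $\epsilon$ a generator of its
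socle. An $R_\fm$-algebra $T$ is pure if and only if $\epsilon\otimes1\neq0$
in $E\otimes_R T$ \cite[Lemma~2.1]{HH95}.

Let $T$ be regular and pure over $R_\fm$. By Popescu's theorem
\cite[Tag~07GC]{SP}, $T$ is a filtered colimit of smooth $\C$-algebras, and
$R\to T$ factors through one of them, say $S$. Then $\epsilon\otimes 1\neq0$
in $E\otimes_RS$. Let $\fn$ be a maximal ideal containing the annihilator of
this element. It lies over $\fm$, and $R_\fm\to S_\fn$ is pure. For the
normality, see \cite[Proposition~6.15]{HR74}.

In {\bf 2}, the map $R_\fm\to M$ is pure with finitely presented cokernel, and
hence it splits. As for {\bf 3}, the map $E\to E\otimes_{\hat R}\hat S$ is
injective, and so it has an $\hat R$-linear retraction. This corresponds to a
map $\rho:\hat S\to\Hom_{\hat R}(E,E)=\hat R$ with $\rho(1)=1$.
\end{proof}

\para\label{formal.par}
Shrinking $X$, we assume from now on that $X$ is normal. By
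Lemma~\ref{reduction.lem}, {\bf 3}, the assumption in (\ref{setting.par})
depends only on $\hat R$. Indeed, any Noetherian local ring with completion
$\hat R$ is a pure subring of $\hat S$.

\begin{lemma}\label{derivation.lem}
Let $(C,\fn)$ be a complete Noetherian local $\C$-algebra with residue field
$\C$. Let $\theta$ be a $\C$-derivation of $C$ with $\theta(\fn)\subset\fn$,
whose eigenvalues on $\fn/\fn^2$ are positive integers. Then $C$ is conical.
\end{lemma}

\begin{proof}
The eigenvalues of $\theta$ on $\fn^l/\fn^{l+1}$ are integers $\geq l$. So the
generalized eigenspace of $\theta$ on $C/\fn^l$ for the eigenvalue $j$ is
independent of $l>j$. Let $A_j\subset C$ be the inverse limit of these spaces.
Then $C=\prod_{j\geq0}A_j$, $A_0=\C$, and $A_iA_j\subset A_{i+j}$.

Take homogeneous elements of $A=\bigoplus_jA_j$ which give a basis of
$\fn/\fn^2$. They generate each algebra $C/\fn^l$, and hence their monomials
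of degree $j$ span $A_j$. Thus $A$ is finitely generated, and $C$ is its
completion.
\end{proof}

\section{Valuations and differential forms}\label{val.sec}

\para\label{a.par}
Unless otherwise stated, a valuation is real valued and trivial on $\C$. Let
$L$ be a finitely generated field over $\C$ of transcendence degree $N$, and
$w$ a valuation of $L$ with valuation ring $\cO_w$. For
$g=(g_1,\ldots,g_N)\in(L^\times)^N$, we write
$\dlog g=\bigwedge_i(dg_i/g_i)$. For $0\neq\Theta\in\Omega_L^N$, we define
\[
a(\Theta,w)=\sup\{w(\Theta/\dlog g)\mid \dlog g\neq0\}\in\mathbb R\cup\{\infty\}.
\]
Clearly, $a(c\Theta,w)=w(c)+a(\Theta,w)$ for $c\in L^\times$. If $D$ is a
prime divisor on a normal model of $L$, then $\dlog g$ has at most a simple
pole along $D$. Hence
\begin{equation}\label{divisor.eq}
a(\Theta,\ord_D)\leq 1+\ord_D\Theta.
\end{equation}
We often use the following remark. If a nonzero top form $\Theta_0$ is an
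$\cO_w$-linear combination of top forms $\Theta_j$, then
$w(\Theta_0/\Theta_j)\geq0$ for some nonzero $\Theta_j$.

\para
Let $w$ be extended to an algebraic closure $\bar L$ of $L$, with valuation
ring $\bar\cO$. A form in $\Omega^p_{\bar L}$ is called {\em integral} if it
is an $\bar\cO$-linear combination of forms
$d\tau_1\wedge\cdots\wedge d\tau_p$ with $\tau_i\in\bar\cO$. Exterior products
and exterior derivatives of integral forms are integral.

\begin{lemma}\label{positive.lem}
If $w$ is nontrivial and $0\neq\Theta\in\Omega^N_L$ is integral, then
$a(\Theta,w)>0$.
\end{lemma}

\begin{proof}
There are algebraically independent $\tau_1,\ldots,\tau_N\in\bar\cO$ such that
$w(\Theta/d\tau)\geq0$, where $d\tau=d\tau_1\wedge\cdots\wedge d\tau_N$. As
$\bar L$ is algebraic over $\C(\tau)$, the valuation $w$ is nontrivial on
$\C(\tau)$. Let $h\in\C[\tau]$ be a nonzero polynomial of the least degree
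with $w(h)>0$. We may assume that $\partial h/\partial\tau_1\neq0$, and then
$w(\partial h/\partial\tau_1)=0$. For $g'=(h,\tau_2,\ldots,\tau_N)$, we get
\[
w(\Theta/\dlog g')\geq w(d\tau/\dlog g')\geq w(h)>0.
\]
It remains to replace $g'$ by a tuple in $L$. Let $M$ be the $\bar\cO$-span of
$\{\dlog b\mid b\in L^\times\}$. By the remark in (\ref{a.par}), it suffices
to show that $\dlog b\in M$ for all $b\in\bar L^\times$.

Let $\cO_1\subset\bar\cO$ be the strict henselization of $\cO_w$, and $L_1$
its field of fractions. As $\cO_1$ is ind-\'etale over $\cO_w$, the module
$\Omega_{\cO_1}$ is generated by the forms $dc=c\dlog c$ with
$0\neq c\in\cO_w$. Each element of $L_1^\times$ is the product of an element
of $L^\times$ and a unit of $\cO_1$. So $\dlog b\in M$ for $b\in L_1^\times$.

Let $L_2/L_1$ be an extension of finite degree $n$. As the residue
characteristic is zero, the index of the value groups is $n$, and each unit of
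the valuation ring of $L_2$ is an $n$th power, see \cite{EP}. Hence $L_2$ has
a basis $\pi_1,\ldots,\pi_n$ over $L_1$ such that $\pi_j^n\in L_1$ and the
$w(\pi_j)$ are distinct modulo $w(L_1^\times)$. If $b=\sum_jc_j\pi_j\neq0$
with $c_j\in L_1$, then $w(c_j\pi_j)\geq w(b)$ for each $j$. Thus
\[
\dlog b=\sum_{c_j\neq0}\frac{c_j\pi_j}{b}
\Bigl(\dlog c_j+\frac1n\dlog\pi_j^n\Bigr)\in M.
\qedhere
\]
\end{proof}

\begin{lemma}\label{Gauss.lem}
Let $L=K(e)$ with $e$ transcendental over $K$. Let $u$ be a valuation of $K$,
let $\gamma\in\mathbb R$, and define $w$ by
$w(\sum_kc_ke^k)=\min_k(u(c_k)+k\gamma)$. Then
$a(\dlog e\wedge\eta,w)\leq a(\eta,u)$ for each nonzero top form $\eta$ of
$K$.
\end{lemma}

\begin{proof}
For $b=\sum_kc_ke^k\neq0$, we have
\[
\dlog b=\sum_{c_k\neq0}(c_ke^k/b)(\dlog c_k+k\dlog e),
\]
and the coefficients lie in $\cO_w$. So each $\dlog g$ with
$g\in(L^\times)^N$ is an $\cO_w$-linear combination of forms
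$\dlog e\wedge\dlog c$ with $c\in(K^\times)^{N-1}$. Now use the remark in
(\ref{a.par}).
\end{proof}

\para\label{JM.par}
Let $P$ be a regular integral separated scheme essentially of finite type over
$\C$, and $u$ a valuation of its function field which has a center on $P$. The
log discrepancy of Jonsson and Musta\c t\u a \cite[section~5]{JM} is
\[
A_P(u)=\sup\,\bigl(u(K_{P'/P})+u(D)\bigr).
\]
Here $P'\to P$ runs through the proper birational morphisms with $P'$ regular,
and $D$ through the reduced simple normal crossing divisors on $P'$ containing
the exceptional locus.

Let $\eta$ generate the canonical sheaf of $P$ at the center of $u$. Given
$g$, we can choose $(P',D)$ so that $\dlog g$ is a section of
$\omega_{P'}(D)$. Hence
\begin{equation}\label{discrepancy.eq}
a(\eta,u)\leq A_P(u).
\end{equation}

For a graded sequence $\fb_\bullet$ of nonzero ideals on $P$, we set
$u(\fb_\bullet)=\inf_ku(\fb_k)/k$.

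\begin{lemma}[Jonsson--Musta\c t\u a]\label{JM.lem}
Let $\fq$ be a nonzero ideal on $P$, and $\delta>0$. Assume that
$A_P(u)+u(\fq)>\delta\,u(\fb_\bullet)$ for every nontrivial valuation $u$
having a center on $P$. Then there exist $k\geq1$ and a rational number
$c>\delta$ such that $A_P(u)+u(\fq)>(c/k)\,u(\fb_k)$ for every divisorial
valuation $u$ having a center on $P$.
\end{lemma}

\begin{proof}
Let $\alpha_k$ be the supremum of $u(\fb_k)/(A_P(u)+u(\fq))$ over the
divisorial valuations. The limit $\alpha=\lim_k\alpha_k/k$ is the Arnold
multiplicity $\operatorname{Arn}^{\fq}(\fb_\bullet)$ of \cite[section~2]{JM}.
If $\alpha>0$, then $\alpha=u(\fb_\bullet)/(A_P(u)+u(\fq))$ for some
nontrivial valuation $u$, by \cite[Theorem~7.3]{JM}. So $\alpha<1/\delta$ in
any case. Take $k$ and $c$ with $\alpha_k/k<1/c<1/\delta$.
\end{proof}

\section*{\large Chapter~1. Main Results}

\section{Lifting of bounded forms}\label{lift.sec}

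\para\label{bounded.par}
Let $p\geq1$. Let $L$ be a finitely generated field over $\C$, let $R\to L$ be
a $\C$-algebra map, not necessarily injective, and let
$\xi\in L\otimes_R\Omega_R^p$. We denote the image of $\xi$ in $\Omega_L^p$ by
$\xi_L$. For $k\geq0$ and $\sigma\in\Hom_R(\Sym^k\Omega_R^p,R)$, we set
\[
\sigma(\xi)=(1\otimes\sigma)(\xi^k)\in L.
\]
Let $w$ be a valuation of $L$. We say that $\xi$ is {\em bounded at $w$} if
$R\to L$ extends to a map $R_\fm\to\cO_w$, and $\sigma(\xi)\in\cO_w$ for all
$k$ and $\sigma$.

\begin{proposition}\label{lift.prop}
Assume that $w$ is nontrivial and $\xi$ is bounded at $w$. Then $\xi_L$ is
integral with respect to some extension of $w$ to $\bar L$.
\end{proposition}

\begin{proof}
Let $S$ be as in Lemma~\ref{reduction.lem}, and let $y_1,\ldots,y_n$ generate
it as a $\C$-algebra. As $\Omega_S^p$ is projective and is generated by the
forms $dy_I=dy_{i_1}\wedge\cdots\wedge dy_{i_p}$, there are $S$-linear maps
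$\theta_I:\Omega^p_S\to S$ such that
\begin{equation}\label{dual.eq}
\beta=\sum_I\theta_I(\beta)\,dy_I\qquad(\beta\in\Omega_S^p).
\end{equation}
We use the same symbol for the composite $\Omega^p_R\to\Omega_S^p\to S$, and
set $u_I=(1\otimes\theta_I)(\xi)\in L\otimes_RS$. Let $B$ be the
$\cO_w$-subalgebra of $L\otimes_RS$ generated by the $y_i$ and the $u_I$.

We claim that $\fm_wB\neq B$, where $\fm_w$ is the maximal ideal of $\cO_w$.
Assume the contrary. Then there is a relation
\begin{equation}\label{relation.eq}
1=\sum_jc_jb_j\qquad(c_j\in\fm_w),
\end{equation}
in which each $b_j$ is of the form $s\,u_{I_1}\cdots u_{I_k}$ with $s\in S$.
To such an element we attach the $R$-linear map
\[
\psi_j:\Sym^k\Omega_R^p\to S,\qquad
\beta_1\cdots\beta_k\mapsto\frac s{k!}\sum_{\pi\in\mathfrak S_k}
\prod_{i=1}^k\theta_{I_i}(\beta_{\pi(i)}).
\]
Then $b_j=(1\otimes\psi_j)(\xi^k)$. Choose a finitely generated
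$R_\fm$-submodule $M$ of $R_\fm\otimes_RS$ which contains $1$ and the images
of the $\psi_j$, and which is so large that (\ref{relation.eq}) holds in
$L\otimes_RM$. Let $\rho:M\to R_\fm$ be a linear map with $\rho(1)=1$, as in
Lemma~\ref{reduction.lem}, {\bf 2}.

We can write $\rho\psi_j=\sigma_j/r$ with
$\sigma_j\in\Hom_R(\Sym^k\Omega^p_R,R)$ and $r\in R\setminus\fm$. Applying
$1\otimes\rho$ to (\ref{relation.eq}), we get $1=\sum_jc_j\sigma_j(\xi)/r$.
The right-hand side lies in $\fm_w$, since $\xi$ is bounded at $w$. This is a
contradiction, and the claim is proved.

Take a prime ideal $\fq\supset\fm_wB$ of $B$ and a minimal prime
$\fp\subset\fq$. As $B$ is torsion-free over $\cO_w$, we have
$\fp\cap\cO_w=0$. Let $L'$ be the field of fractions of $B/\fp$, and $\cO'$ a
valuation ring of $L'$, of any rank, which dominates $(B/\fp)_\fq$. Then
$(L',\cO')$ is an extension of the valued field $(L,\cO_w)$. The $L$-algebra
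map
\[
L\otimes_RS=L\otimes_{\cO_w}B\to L'
\]
sends the $y_i$ and the $u_I$ into $\cO'$.

Extend $\cO'$ to an algebraic closure of $L'$, and restrict it to $\bar L$.
This gives an extension of $w$. As $L\otimes_RS$ is of finite type over $L$,
the existence of a map as above is an existential statement about valued
fields, with parameters in $L$. By A.~Robinson's theorem \cite{Robinson}, an
algebraically closed field with a nontrivial valuation is existentially closed
in each valued extension field. Hence there is an $L$-algebra map
$\varphi:L\otimes_RS\to\bar L$ with $\varphi(y_i),\varphi(u_I)\in\bar\cO$. By
(\ref{dual.eq}),
\[
\xi_L=\sum_I\varphi(u_I)\,d\varphi(y_{i_1})\wedge\cdots\wedge
d\varphi(y_{i_p}),
\]
which is integral.
\end{proof}

\section{The affine closure of the cotangent bundle}\label{cotangent.sec}

\para
Let $U$ be the smooth locus of $X$. Set
\[
\Sigma=\Gamma(T^*U,\cO)=\bigoplus_{k\geq0}\Sigma_k,
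\]
where $\Sigma_k$ consists of the functions of degree $k$ along the fibers. As
$X$ is normal, $X\setminus U$ has codimension two or more, and
\[
\Sigma_k=\Hom_R(\Sym^k\Omega_R,R).
\]
Under this identification, the value of $\sigma$ at a covector $\xi$ is the
element $\sigma(\xi)$ of (\ref{bounded.par}). In particular, $\Sigma_0=R$.

Set $W=\Spec\Sigma$, and let $o\in W$ be the point given by
$\fm\oplus\bigoplus_{k>0}\Sigma_k$. Let $\lambda$ be the tautological $1$-form
on $T^*U$. Set $\omega=d\lambda$ and $\Theta=\omega^d$.

\begin{lemma}\label{Liouville.lem}
Let $w$ be a nontrivial valuation of $L=\C(T^*U)$ which is nonnegative on
$\Sigma$ and on $R_\fm$. Then $a(\Theta,w)>0$.
\end{lemma}

\begin{proof}
The generic point of $T^*U$ is an element $\xi\in L\otimes_R\Omega_R$. It is
bounded at $w$, and $\xi_L=\lambda$. By Proposition~\ref{lift.prop}, $\lambda$
is integral. Hence so is $\Theta$, and Lemma~\ref{positive.lem} applies.
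\end{proof}

\begin{proposition}\label{symplectic.prop}
After replacing $X$ by an affine open neighborhood of $x$, the following hold.
\begin{enumerate}
\item[\bf 1] $\Sigma$ is a finitely generated $\C$-algebra.
\item[\bf 2] $W$ is normal, and $T^*U$ is an open subset of $W$ whose
complement has codimension two or more.
\item[\bf 3] $\omega$ extends to a symplectic form on the smooth locus of $W$,
and $W$ has canonical singularities near $o$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf 1}. Let $P^\circ\to U$ be the bundle of lines in $T^*U$, so that
$H^0(P^\circ,\cO(k))=\Sigma_k$ for $k\geq0$. Choose a smooth variety $P$
projective over $X$ such that the inverse image of $U$ is $P^\circ$, and
$E=P\setminus P^\circ$ is a divisor. Extend $\cO(1)$ to a line bundle $\zeta$
on $P$.

Let $e$ and $\eta$ be local generators of $\zeta$ and of $\omega_P$. We regard
$e$ as a rational function of degree one on $T^*U$. Then $\C(T^*U)=\C(P)(e)$.
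As $\Theta$ is homogeneous of degree $d$, we can write
\begin{equation}\label{Theta.eq}
\Theta=\phi\,e^d\dlog e\wedge\eta\qquad(\phi\in\C(P)).
\end{equation}
The divisors of the functions $\phi$ glue to a divisor $F\sim K_P+d\zeta$. It
is supported on $E$, since $\Theta$ vanishes nowhere on $T^*U$.

Let $D$ be a component of $E$ with local equation $t$, and let $e$ generate
$\zeta$ at the generic point of $D$. Let $\xi_e\in\C(P)\otimes_R\Omega_R$ be
the point of the tautological line at which $e=1$. For some $C\geq0$, the
element $t^C\xi_e$ comes from $\cO_{P,D}\otimes_R\Omega_R$. For
$\sigma\in\Sigma_k$ we have $\sigma/e^k=\sigma(\xi_e)$, and so
$\ord_D(\sigma/e^k)\geq-Ck$. Adding a large multiple of $E$ to $\zeta$, we may
therefore assume that
\[
H^0(P,k\zeta)=\Sigma_k\quad(k\geq0),\qquad F\geq0.
\]
Let $\fb_k$ be the base ideal of $|k\zeta|$. It is trivial on $P^\circ$, since
the tangent bundle of the quasi-affine variety $U$ is globally generated.

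Set $P_\fm=P\times_X\Spec R_\fm$, and let $u$ be a nontrivial valuation of
$\C(P)$ having a center on $P_\fm$. Take $e$ and $\eta$ at the center of $u$.
Extend $u$ to $\C(T^*U)$ as in Lemma~\ref{Gauss.lem}, with
$w(e)=-u(\fb_\bullet)$. For $\sigma\in\Sigma_k$, we have
\[
w(\sigma)=u(\sigma/e^k)-k\,u(\fb_\bullet)\geq0.
\]
So Lemma~\ref{Liouville.lem} applies to $w$. By (\ref{Theta.eq}),
Lemma~\ref{Gauss.lem}, and (\ref{discrepancy.eq}),
\[
0<a(\Theta,w)\leq u(F)-d\,u(\fb_\bullet)+A_{P_\fm}(u).
\]
Thus the assumption of Lemma~\ref{JM.lem} holds on $P_\fm$, with $\delta=d$
and $\fq=\cO(-F)$. Let $k$ and $c>d$ be as in that lemma.

Let $\mu:P'\to P$ be a log resolution of $\fb_k\cdot\cO(-E)$ which is an
isomorphism over $P^\circ$. Write $\mu^*(k\zeta)\sim M+Z$, where
$\fb_k\cO_{P'}=\cO(-Z)$ and $|M|$ is free. Set
\[
G=K_{P'/P}+\mu^*F-(c/k)Z.
\]
Its support is contained in $\mu^{-1}(E)$. The components of $G$ whose images
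in $X$ contain $x$ have coefficients $>-1$. Shrinking $X$, we may assume that
there are no other components. Write $G=G^+-G^-$, with $G^+$ and $G^-$
effective and without common components.

Take general $M_1,\ldots,M_l\in|M|$ with $l>c/k$, and set
$\Delta=G^-+\frac c{kl}\sum_iM_i$. Then $(P',\Delta)$ is klt, and
\[
K_{P'}+\Delta\sim_\Q(c-d)\mu^*\zeta+G^+.
\]
This divisor is big over $X$. For a klt pair projective over $X$ whose log
canonical divisor is big over $X$, the relative log canonical ring is finitely
generated \cite[Theorem~1.2]{BCHM}.

For sufficiently divisible $m$, the space of sections of
$m((c-d)\mu^*\zeta+G^+)$ contains $H^0(P,m(c-d)\zeta)$, and it is contained in
the space of sections over $P^\circ$. Both of these are $\Sigma_{m(c-d)}$. So
a Veronese subring of $\Sigma$ is finitely generated. As $\Sigma$ is a domain,
it is finitely generated.

{\bf 2}. The ring $\Sigma$ is normal, since $T^*U$ is smooth. For $r\in R$
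with $X_r\subset U$, we have $W_r=T^*X_r$. So $T^*U$ is open in $W$. If the
complement contained a prime divisor $D$, then $\cO_W(D)$ would have a global
section not in $\Sigma$. Such a section is regular on $T^*U$, which is absurd.

{\bf 3}. By {\bf 2}, $\omega$ extends to a closed form on the smooth locus of
$W$, and $\Theta$ generates the canonical sheaf of $W$. So the extension is
nondegenerate. Let $D$ be a prime divisor on a resolution of $W$ whose image
contains $o$. Then $\ord_D$ is nonnegative on $\Sigma$ and on $R_\fm$. By
Lemma~\ref{Liouville.lem} and (\ref{divisor.eq}), the integer $\ord_D\Theta$
is nonnegative. Hence $W$ has canonical singularities near $o$.
\end{proof}

\section{Existence of a grading}\label{grading.sec}

\para
By Proposition~\ref{symplectic.prop} and \cite[Theorem~6]{Namikawa}, $o\in W$
is a symplectic singularity in the sense of Beauville \cite{Beauville}. We use
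the following solution of Kaledin's conjecture.

\begin{theorem}[{\cite[Theorem~1.2]{XZG}}]\label{Kaledin.thm}
The completed local ring of a complex variety at a symplectic singularity is
conical.
\end{theorem}

The grading given by this theorem need not be compatible with the inclusion
$R\subset\Sigma$. We correct it by an automorphism.

\begin{proof}[Proof of Theorem~\ref{main.thm}, {\bf 1}]
Let $C=\hat\cO_{W,o}$, and let $N$ be its Zariski cotangent space. The group
$\C^\times$ acts on $C$ in two ways. One action comes from
Theorem~\ref{Kaledin.thm}, and the other from the grading of $\Sigma$. They
induce one-parameter subgroups $\alpha$ and $\beta$ of $GL(N)$, respectively.
The weights of $\alpha$ are positive, and the fixed subspace of $\beta$ is
$\fm/\fm^2$.

The subgroup $H$ of $GL(N)$ generated by the images of $\alpha$ and $\beta$ is
closed and connected \cite[(2.2)]{Borel}. Its maximal tori are conjugate, and
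so $h\alpha h^{-1}$ commutes with $\beta$ for some $h\in H$. Being a product
of values of $\alpha$ and $\beta$, the element $h$ lifts to an automorphism of
$C$. Transporting the grading of Theorem~\ref{Kaledin.thm} by this
automorphism, we may assume that $\alpha$ commutes with $\beta$. Let $\theta$
be the Euler derivation of $C$ for this grading. Its action on $N$ preserves
$\fm/\fm^2$, and its eigenvalues are positive integers.

The inclusion $R\to\Sigma$ and the projection $\Sigma\to R$ induce ring maps
$\iota:\hat R\to C$ and $\pi:C\to\hat R$ with $\pi\iota=\mathrm{id}$. So
$\pi\theta\iota$ is a derivation of $\hat R$ preserving the maximal ideal. It
acts on $\fm/\fm^2$ as $\theta$ does. By Lemma~\ref{derivation.lem}, $\hat R$
is conical.
\end{proof}

\begin{corollary}
The pointed variety $(X,x)$ has an \'etale neighborhood in common with the
vertex of $\Spec A$, where $A$ is a positively graded algebra with completion
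$\hat R$. Moreover, $A$ is a graded direct summand of the regular ring
$\hat S[t]$, graded by the degree in $t$.
\end{corollary}

\begin{proof}
The first assertion follows from \cite[Corollary~2.6]{Artin}. For the second,
map $a\in A_j$ to $at^j$. Let $\rho:\hat S\to\hat R=\prod_jA_j$ be as in
Lemma~\ref{reduction.lem}, {\bf 3}. Sending $st^j$ to the $j$th component of
$\rho(s)$ gives an $A$-linear retraction.
\end{proof}

\section{Fields of definition}\label{field.sec}

\para
In this section, $A=\bigoplus_{j\geq0}A_j$ is any finitely generated graded
algebra with $A_0=\C$ whose completion is $\hat R$.

\begin{lemma}\label{extension.lem}
Each derivation $\partial$ of the field $\C$ extends to a degree-preserving
derivation of the ring $A$.
\end{lemma}

\begin{proof}
Let $\rho:\hat S\to\hat R$ be as in Lemma~\ref{reduction.lem}, {\bf 3}. The
ring $\hat S$ is a power series ring over $\C$, on which we let $\partial$ act
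through the coefficients. As $\rho$ is $\hat R$-linear and $\rho(1)=1$, the
map $\rho\partial:A\to\hat R=\prod_jA_j$ is a derivation extending $\partial$.
For $a\in A_j$, let $\delta(a)$ be the $j$th component of $\rho\partial(a)$.
Then $\delta$ is the desired derivation.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main.thm}, {\bf 2}]
Write $A=T/I$, where $T=\C[x_1,\ldots,x_n]$ is positively graded and $I$ is
generated in degrees $\leq m$. The subspaces $I_j\subset T_j$, $j\leq m$, give
a point $h\in Y(\C)$ of a product $Y$ of Grassmannians over $\Qb$. The
identity component $G$ of the group of graded automorphisms of $T$ is defined
over $\Qb$, and it acts on $Y$. It suffices to show that the orbit $G(\C)h$
contains a $\Qb$-point.

Let $\partial$ be a derivation of $\C$. It defines the tangent vector
$\phi\mapsto\partial(\phi(h))$ at $h$, where $\phi$ runs through the rational
functions on the $\Qb$-variety $Y$ which are regular at $h$. This tangent
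vector is given by the maps $I_j\to T_j/I_j$ obtained by applying $\partial$
to the coefficients. By Lemma~\ref{extension.lem}, there is a
degree-preserving $\C$-derivation $\theta$ of $T$ such that $\partial+\theta$
preserves $I$. So our tangent vector is the one induced by
$-\theta\in\operatorname{Lie}G_\C$, and it is tangent to the orbit of $h$.

Let $B\subset Y$ be the smallest closed $\Qb$-subvariety containing $h$, and
$V$ the closure of $GB$. By Rosenlicht's theorem \cite{Rosenlicht}, some dense
$G$-stable open subset $V_0$ of $V$ has a geometric quotient $q:V_0\to Q$ over
$\Qb$. As $V_0$ is $G$-stable, it meets $B$, and hence $h\in V_0(\C)$.

Let $\phi$ be a rational function on $Q$ which is regular at $q(h)$. As
$\phi\circ q$ is constant on the orbit of $h$, we have
$\partial(\phi(q(h)))=0$ for every $\partial$. So $\phi(q(h))\in\Qb$. Thus
$q(h)$ is a $\Qb$-point of $Q$. The fiber over it has a $\Qb$-point, and this
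point lies in $G(\C)h$.
\end{proof}

\section*{\large Chapter~2. Examples and Applications}

\section{Isolated hypersurface singularities}\label{hyper.sec}

\para
We first describe the polynomial functions of a decomposable $2$-form on a
hypersurface. The following is a local counterpart of the vanishing theorem
for twisted symmetric vector fields on projective hypersurfaces in \cite{HLS}.

\begin{lemma}\label{minors.lem}
Let $r\geq3$, and let $Y$ be an irreducible affine open neighborhood of $0$ in
a hypersurface $\{g=0\}\subset\C^r$. Assume that $dg$ vanishes nowhere on
$Y^\circ=Y\setminus\{0\}$. Let $\sigma$ be a regular function on the total
space of $\Omega^2_{Y^\circ}$, homogeneous of degree $k\geq1$ along the
fibers. Then, for $\alpha,\beta\in V=\bigoplus_i\C\,dx_i$, the function
$\sigma(\alpha\wedge\beta)$ is a homogeneous polynomial of degree $k$ in the
coordinates of $dg\wedge\alpha\wedge\beta\in\bigwedge^3V$, with coefficients
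in $\Gamma(Y,\cO)$.
\end{lemma}

\begin{proof}
Let $\mathrm{Gr}$ be the Grassmannian of three-dimensional subspaces
$\Pi\subset V$, and $\mathcal Q$ its quotient bundle of rank $r-3$. The form
$dg$ gives a section of $\mathcal Q$ on $Y^\circ\times\mathrm{Gr}$. Its zero
scheme $\Gamma=\{(y,\Pi)\mid dg(y)\in\Pi\}$ is smooth of codimension $r-3$. On
$\Gamma$, the rule $dg\wedge\alpha\wedge\beta\mapsto\alpha\wedge\beta$ maps
$\cO(-1)=\bigwedge^3\Pi$ to the pullback of $\Omega^2_{Y^\circ}$. So $\sigma$
gives a section of $\cO(k)$ on $\Gamma$. As $Y$ is normal, it suffices to
extend this section to $Y^\circ\times\mathrm{Gr}$.

By the Koszul resolution of the ideal of $\Gamma$, it is enough to show that
\[
H^j\bigl(Y^\circ\times\mathrm{Gr},({\textstyle\bigwedge}^j\mathcal Q^*)(k)\bigr)=0
\qquad(1\leq j\leq r-3).
\]
The bundle $(\bigwedge^j\mathcal Q^*)(k)\cong(\bigwedge^{r-3-j}\mathcal Q)(k-1)$
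has no higher cohomology on $\mathrm{Gr}$, by Bott's theorem. As $Y$ is
Cohen--Macaulay of dimension $r-1$, we have $H^j(Y^\circ,\cO)=0$ for
$1\leq j\leq r-3$. The K\"unneth formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ADE.thm}]
By the splitting lemma and finite determinacy \cite[Chapter~I]{GLS}, together
with (\ref{formal.par}), we may assume that $X$ is a neighborhood of $x=0$ in
the hypersurface
\[
g(x_1,\ldots,x_r)+z_1^2+\cdots+z_s^2=0,
\]
where $g\in(x_1,\ldots,x_r)^3$ is a polynomial with an isolated critical point
at the origin. We may also assume that $U=X\setminus\{0\}$. As $X$ is normal
and singular, $r+s\geq3$. If $r\leq1$, then $x$ is of type $A_k$. So let
$r\geq2$.

Define $Y\subset X$ by $z_1=\cdots=z_s=0$ if $r\geq3$, and by
$z_2=\cdots=z_s=0$ if $r=2$. After shrinking $X$, this is a normal variety of
dimension at least two, and $Y^\circ=Y\setminus\{0\}$ is smooth. Along
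$Y^\circ$, the tangent bundle of $X$ is the direct sum of the tangent bundle
of $Y$ and the span of the $\partial/\partial z_j$ for those $z_j$ which
define $Y$. Extension by zero thus embeds $\Omega^2_{Y^\circ}$ in
$\Omega^2_X|_{Y^\circ}$. In particular, each
$\sigma\in\Hom_R(\Sym^k\Omega^2_R,R)$ restricts to a regular function on the
total space of $\Omega^2_{Y^\circ}$. Set $L=\C(Y)$.

Assume that $r\geq3$. Let $D$ be an exceptional prime divisor of the
normalized blow-up of $Y$ at $0$, and set $w=\ord_D$. The coordinates define a
finite map $D\to\mathbb P^{r-1}$, and $\dim D=r-2\geq1$. After renumbering
them, we have
\[
w(x_1)=w(x_2)=\min_iw(x_i)>0,
\]
and $x_2/x_1$ is not constant on $D$. Set
\[
\xi=\frac{dx_1\wedge dx_2}{x_1x_2}\in L\otimes_R\Omega_R^2.
\]
The coordinates of $dg\wedge dx_1\wedge dx_2$ lie in $(x_1,\ldots,x_r)^2$. By
Lemma~\ref{minors.lem}, $\sigma(dx_1\wedge dx_2)|_Y$ lies in
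$(x_1,\ldots,x_r)^{2k}$ for each $\sigma$ of degree $k$. So $\xi$ is bounded
at $w$. By Proposition~\ref{lift.prop}, the form
$\xi_L=\dlog x_1\wedge\dlog(x_2/x_1)$ is integral.

Choose $\tau_3,\ldots,\tau_{r-1}\in\cO_w$ whose residues, together with that
of $x_2/x_1$, form a transcendence basis of $\C(D)$. Then the top form
$\xi_L\wedge d\tau_3\wedge\cdots\wedge d\tau_{r-1}$ is integral, and it has a
simple pole along $D$. This contradicts Lemma~\ref{positive.lem} and
(\ref{divisor.eq}).

Hence $r=2$, and $Y$ is the surface $g+z_1^2=0$. Let $\eta$ be a generator of
$\omega_Y$, and let $\xi\in L\otimes_R\Omega_R^2$ be its extension by zero.
Each $\sigma(\xi)$ is regular on $Y^\circ$, and hence on $Y$. So $\xi$ is
bounded at $\ord_D$ for every prime divisor $D$ over $Y$ with center $0$. By
Proposition~\ref{lift.prop}, Lemma~\ref{positive.lem}, and (\ref{divisor.eq}),
we have $\ord_D\eta\geq0$. Thus $Y$ is canonical at $0$, and it is a rational
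double point \cite[section~4.2]{KM}. Adding squares of new variables preserves
the type of a simple singularity. So $x$ is simple.
\end{proof}

\section{Section rings and positive characteristic}\label{ex.sec}

\begin{corollary}
Let $Z$ be a normal complex projective variety, and $\mathcal L$ an ample line
bundle. If $\bigoplus_{j\geq0}H^0(Z,\mathcal L^{\otimes j})$ is a pure subring
of a regular ring, then $Z$ is defined over a number field. In particular,
only countably many isomorphism classes of projective varieties have such a
section ring.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{main.thm}, {\bf 2} to the section ring at its vertex, and
take $\Proj$.
\end{proof}

\begin{example}
Theorem~\ref{ADE.thm} fails over an algebraically closed field $k$ of
characteristic $p\geq5$. Let $f=z^p-xy-u^{p+1}$ and $R=k[[x,y,z,u]]/(f)$. This
is an isolated singularity. It is not simple, since the curve $z^p=u^{p+1}$
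has multiplicity greater than three.

The ring $R[1/u]$ is regular, and $uf^{p-1}$ contains the monomial
$u(xy)^{p-1}$. So $R$ is strongly $F$-regular by Glassbrenner's criterion
\cite{Glassbrenner}. Hence it is a direct summand of each module-finite
extension \cite{HH94}. The regular ring $k[[x^{1/p},y^{1/p},u^{1/p}]]$ is such
an extension.
\end{example}

\begin{thebibliography}{BCHM}

\bibitem[Art]{Artin} M.~Artin, Algebraic approximation of structures over
complete local rings, {\em Publ. Math. IH\'ES} {\bf 36} (1969), 23--58.

\bibitem[Bea]{Beauville} A.~Beauville, Symplectic singularities,
{\em Invent. Math.} {\bf 139} (2000), 541--549.

\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~D.~Hacon, and J.~McKernan,
Existence of minimal models for varieties of log general type,
{\em J. Amer. Math. Soc.} {\bf 23} (2010), 405--468.

\bibitem[Bor]{Borel} A.~Borel, {\em Linear Algebraic Groups}, 2nd ed.,
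Springer (1991).

\bibitem[Bou]{Boutot} J.-F.~Boutot, Singularit\'es rationnelles et quotients
par les groupes r\'eductifs, {\em Invent. Math.} {\bf 88} (1987), 65--68.

\bibitem[BGLM]{BGLM} L.~Braun, D.~Greb, K.~Langlois, and J.~Moraga, Reductive
quotients of klt singularities, {\em Invent. Math.} {\bf 237} (2024),
1643--1682.

\bibitem[EP]{EP} A.~J.~Engler and A.~Prestel, {\em Valued Fields}, Springer
(2005).

\bibitem[FL]{FL} B.~Fu and J.~Liu, Hamiltonian reductions as affine closures
of cotangent bundles, arXiv:2601.03068.

\bibitem[Gla]{Glassbrenner} D.~Glassbrenner, Strong $F$-regularity in images
of regular rings, {\em Proc. Amer. Math. Soc.} {\bf 124} (1996), 345--353.

\bibitem[GLS]{GLS} G.-M.~Greuel, C.~Lossen, and E.~Shustin,
{\em Introduction to Singularities and Deformations}, Springer (2007).

\bibitem[HH1]{HH94} M.~Hochster and C.~Huneke, Tight closure of parameter
ideals and splitting in module-finite extensions, {\em J. Algebraic Geom.}
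{\bf 3} (1994), 599--670.

\bibitem[HH2]{HH95} M.~Hochster and C.~Huneke, Applications of the existence
of big Cohen--Macaulay algebras, {\em Adv. Math.} {\bf 113} (1995), 45--117.

\bibitem[HR]{HR74} M.~Hochster and J.~L.~Roberts, Rings of invariants of
reductive groups acting on regular rings are Cohen--Macaulay,
{\em Adv. Math.} {\bf 13} (1974), 115--175.

\bibitem[HLS]{HLS} A.~H\"oring, J.~Liu, and F.~Shao, Examples of Fano
manifolds with non-pseudoeffective tangent bundle, {\em J. London Math. Soc.}
{\bf 106} (2022), 27--59.

\bibitem[JM]{JM} M.~Jonsson and M.~Musta\c t\u a, Valuations and asymptotic
invariants for sequences of ideals, {\em Ann. Inst. Fourier} {\bf 62} (2012),
2145--2209.

\bibitem[KW]{KW} V.~Kac and K.-i.~Watanabe, Finite linear groups whose ring of
invariants is a complete intersection, {\em Bull. Amer. Math. Soc.} {\bf 6}
(1982), 221--223.

\bibitem[Kal]{Kaledin} D.~Kaledin, Symplectic singularities from the Poisson
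point of view, {\em J. Reine Angew. Math.} {\bf 600} (2006), 135--156.

\bibitem[KM]{KM} J.~Koll\'ar and S.~Mori, {\em Birational Geometry of
Algebraic Varieties}, Cambridge (1998).

\bibitem[Kon]{Kononenko} N.~Kononenko, Affinizations of cotangent bundles of
reductive group compactifications, arXiv:2612.34489.

\bibitem[Loc]{Finite} {\em Local structure of finite morphisms from smooth
varieties}, preprint, arXiv:2612.27890.

\bibitem[Lun]{Luna} D.~Luna, Slices \'etales, {\em M\'em. Soc. Math. France}
{\bf 33} (1973), 81--105.

\bibitem[Mal]{Mallory} D.~Mallory, Homogeneous coordinate rings as direct
summands of regular rings, arXiv:2206.03621.

\bibitem[Nam]{Namikawa} Y.~Namikawa, Extension of $2$-forms and symplectic
varieties, {\em J. Reine Angew. Math.} {\bf 539} (2001), 123--147.

\bibitem[NO]{NO} Y.~Namikawa and Y.~Odaka, Canonical torus action on
symplectic singularities, arXiv:2503.15791.

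\bibitem[Rob]{Robinson} A.~Robinson, {\em Complete Theories}, North-Holland
(1956).

\bibitem[Ros]{Rosenlicht} M.~Rosenlicht, A remark on quotient spaces,
{\em An. Acad. Brasil. Ci.} {\bf 35} (1963), 487--489.

\bibitem[Sch]{Schoutens} H.~Schoutens, Log-terminal singularities and
vanishing theorems via non-standard tight closure, {\em J. Algebraic Geom.}
{\bf 14} (2005), 357--390.

\bibitem[Smi]{Smith} K.~E.~Smith, The $D$-module structure of $F$-split rings,
{\em Math. Res. Lett.} {\bf 2} (1995), 377--386.

\bibitem[SP]{SP} The Stacks Project Authors, {\em The Stacks Project}.

\bibitem[XuC]{CXu} C.~Xu, K-stability for varieties with a big anticanonical
class, {\em \'Epijournal G\'eom. Alg\'ebrique} (2023).

\bibitem[XZG]{XZG} C.~Xu, Z.~Zhuang, and H.~Guenancia, Stable degeneration,
non-degenerate forms, and Kaledin's conjecture, arXiv:2606.02401.

\bibitem[XuZ]{ZXu} Z.~Xu, Finite covers and quotient singularities,
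arXiv:2612.24504.

\bibitem[Zhu]{Zhuang} Z.~Zhuang, Direct summands of klt singularities,
arXiv:2208.12418.

\end{thebibliography}
\end{document}
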